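# A finitely presented counterexample to Vershik's conjecture on amenable groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Vershik conjectured that, for a finitely generated amenable group, the quotients of successive powers of the augmentation ideal grow subexponentially. We disprove this. We construct a finitely presented elementary amenable group for which these quotients grow exponentially over every field, as do the ranks of the lower central quotients. Without finite presentation, we obtain $d$-generated examples with growth rate arbitrarily close to that of the free group of rank $d$, and residually finite torsion examples.

## 1. Introduction

Let $G$ be a finitely generated group with lower central series $(\gamma_nG)$. Let $K$ be a field and $\varpi$ the augmentation ideal of $KG$. Put
$$a_n(G;K)=\dim_K\varpi^n/\varpi^{n+1},\qquad r_n(G)=\dim_{\mathbb Q}(\gamma_nG/\gamma_{n+1}G)\otimes\mathbb Q .$$

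Does amenability of $G$ force these sequences to grow subexponentially? The problem goes back to Vershik [16, p. 326]. It is stated as his conjecture, for $\mathbb ZG$, in [2]. It appears for arbitrary fields in [4, Problem 4.1(1)] and for $\mathbb F_p$ in [9, Question 14.1].

Bartholdi proved that $G$ is amenable if and only if $KG$ is [1]. The sequel [2] announced a proof of Vershik's conjecture, but its author later reported a mistake in it. The question is still posed as open in [3], of September 2026. The best previous results are the following.

* The conjecture holds for groups of subexponential word growth (Grigorchuk [11]) and for solvable groups (by work of Lichtman [14] and Petrogradsky [15]; see [4, §4]).
* Golod–Shafarevich groups, the classical source of exponential growth of $a_n$, are non-amenable (Ershov [8]).
* If $G$ is amenable, then $\bigoplus\varpi^n/\varpi^{n+1}$ is an amenable algebra. On the other hand, there are amenable Lie algebras of exponential growth. Both results are in Bartholdi [3], which leaves open whether such a Lie algebra can come from an amenable group.

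We show that the conjecture is false, even for finitely presented groups.

**Theorem A.** There are a finitely presented group $\Gamma$ and constants $\lambda>1$ and $n_0$ with the following properties.

1. The second derived subgroup $\Gamma''$ is locally nilpotent. In particular, $\Gamma$ is elementary amenable.
2. For all $n\ge n_0$ and every field $K$, we have $r_n(\Gamma)\ge\lambda^n$ and $a_n(\Gamma;K)\ge\lambda^n$.

Taking $K=\mathbb Q$ also refutes the version for $\mathbb ZG$. If finite presentation is not required, a much shorter construction gives more.

**Theorem B.** For every $d\ge2$ and $0<\varepsilon<1$ there is a $d$-generated group $G$ that is (locally nilpotent)-by-$\mathbb Z$ and residually torsion-free nilpotent, with $a_n(G;K)\ge(d-\varepsilon)^n$ for all $n$ and all fields $K$.

**Theorem C.** For every prime $p$ there is a finitely generated, residually finite, amenable $p$-group $G$ such that $a_n(G;\mathbb F_p)$ grows exponentially.

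One cannot take $\varepsilon=0$ in Theorem B. A $d$-generated group has $a_n\le d^n$, and if equality holds for all $n$, then the group is free, by the Magnus embedding.

**Method.** Section 2 proves Theorems B and C. It uses monomial relations to make an ideal locally nilpotent, in the spirit of [6] and of the Lie algebra examples of Bartholdi and Greenfeld [3]. The new point is to form the monomials from a basis of a group ring adapted to its augmentation filtration.

That construction needs infinitely many relations. For Theorem A we use instead a finite rewriting system that simulates itself (§3). It defines a locally nilpotent quadratic ring with an action of $\mathbb Z^2$ (§4), and $\Gamma$ is an extension by $\mathbb Z^2$ of a Steinberg-type group over this ring (§5).

The self-simulation adapts the fixed-point method of Durand, Romashchenko and Shen [7], which goes back to Gács. Aperiodic hierarchies were used earlier by Ivanov-Pogodaev and Kanel-Belov [12] to obtain nil phenomena from finitely many relations. Section 5 adapts arguments of Baumslag [5] and Krstić–McCool [13]. We prove everything we need from these methods.

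Throughout, $[g,h]=ghg^{-1}h^{-1}$.

## 2. Proof of Theorems B and C

Let $\Lambda$ be $\mathbb Z$ or $\mathbb F_p$. Let $P$ be a finitely generated group, and $\mathfrak p$ the augmentation ideal of $\Lambda P$. Suppose that $\Lambda P$ has an *adapted basis* $\mathcal B$. By this we mean a $\Lambda$-basis containing $1$, with a surjection $\deg:\mathcal B\to\mathbb Z_{\ge0}$ such that each $\mathfrak p^n$ is spanned by the elements of degree at least $n$.

The free product $\Lambda P*\Lambda\langle y_1,\dots,y_r\rangle$ has a basis of monomials
$$b_0y_{j_1}b_1\cdots y_{j_m}b_m\qquad(m\ge0,\ b_i\in\mathcal B).$$
Give such a monomial the weight $m+\sum\deg b_i$. Let $\mathfrak a$ be the ideal generated by $\mathfrak p$ and the $y_j$. Then $\mathfrak a^n$ is spanned by the monomials of weight at least $n$.

Fix an integer $h\ge3$. Call a monomial *bad* if, for some $k\ge1$, the sequence $b_1,\dots,b_{m-1}$ has $h2^{k+1}$ consecutive terms of degree less than $k$. Multiplication on either side does not change these interior terms, so the bad monomials span an ideal. Let $A$ be the quotient, and $Y$ its ideal generated by the $y_j$.

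*The ideal $Y$ is locally nilpotent.* Take finitely many monomials in $Y$. Choose $k$ larger than the degrees of all their terms $b_i$, and of all basis elements occurring in a product of two such terms. A product of more than $h2^{k+1}$ of the given monomials is then a combination of bad monomials.

Hence $1+Y$ is a locally nilpotent group. If $\Lambda=\mathbb F_p$, it is a locally finite $p$-group. Put
$$G=\langle P,\,1+y_1,\dots,1+y_r\rangle\le A^\times .$$
This is an extension of a subgroup of $1+Y$ by $P$.

Since $A$ has a basis of monomials, the powers of $\mathfrak a$ in $A$ intersect in $0$, and each $\mathfrak a^n/\mathfrak a^{n+1}$ is a free $\Lambda$-module of finite rank. So $G$ is residually torsion-free nilpotent if $\Lambda=\mathbb Z$, and residually finite if $\Lambda=\mathbb F_p$.

Let $K$ be a field that is a $\Lambda$-algebra. The map $KG\to K\otimes A$ is onto and takes $\varpi$ onto $K\otimes\mathfrak a$. Thus $a_n(G;K)$ is at least the number of monomials of weight $n$ that are not bad.

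To count these, choose one basis element of each degree $i$ and encode it by $x^i$. Words of length $n$ in $x,y_1,\dots,y_r$ then encode distinct monomials of weight $n$. Consider the words having the letter $x$ at every position in the intervals
$$[\,jh2^k,\ jh2^k+k-1\,]\qquad(j,k\ge1).$$
Every factor of length $h2^{k+1}$ of such a word contains $x^k$, so its monomial is not bad. At most $\sum_k kn/(h2^k)=2n/h$ positions are prescribed. Therefore
$$a_n(G;K)\ge(r+1)^{(1-2/h)n}.\tag{1}$$

**Proof of Theorem B.** Take $\Lambda=\mathbb Z$, $P=\langle t\rangle\cong\mathbb Z$ and $r=d-1$. Put $\beta_i=t^{-\lfloor i/2\rfloor}(t-1)^i$. Each $\beta_i$ involves exactly one power of $t$ not involved in the earlier ones, with coefficient $\pm1$. These powers are $1,t,t^{-1},t^2,\dots$, so the $\beta_i$ form a basis of $\mathbb Z[t^{\pm1}]$.

We have $\beta_i\in\mathfrak p^i$, and $\beta_0,\dots,\beta_{n-1}$ are independent modulo $\mathfrak p^n$. So this basis is adapted, with $\deg\beta_i=i$. Apply (1) with $h$ large. ∎

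**Proof of Theorem C.** Take $\Lambda=\mathbb F_p$ and $r=1$. Let $P$ be a finitely generated, infinite, residually finite $p$-group of subexponential growth; these exist by [10]. Then $P$ is amenable, $\bigcap\mathfrak p^n=0$, and all $\mathfrak p^n/\mathfrak p^{n+1}$ are nonzero. The degree of $b\ne0$ is the largest $n$ with $b\in\mathfrak p^n$, and its leading term is its class in $\mathfrak p^n/\mathfrak p^{n+1}$.

Enumerate $P$ as $g_0=1,g_1,\dots$, and choose $\beta_i$ of maximal degree in the finite set $g_i+\operatorname{span}(g_0,\dots,g_{i-1})$. The $\beta_i$ form a basis. By maximality their leading terms are linearly independent, so the basis is adapted.

The resulting $G$ is an extension of a locally finite $p$-group by $P$, hence an amenable $p$-group. Apply (1). ∎

## 3. A rewriting system that simulates itself

A *rule* on a finite alphabet $\Sigma$ is a map
$$f:\Sigma^2\to(\Sigma^2\times\{0,1\})\cup\{0\}.$$
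A pair $ab$ is *dead* if $f(a,b)=0$. It is a *link* if $f(a,b)=(a,b,1)$.

If $f(a,b)=(a',b',e)$, a *move* replaces a factor $ab$ of a word by $a'b'$. We picture a token at each position of the word. The move exchanges the two tokens if $e=1$ and leaves them in place if $e=0$. In a *coloured word* each token has a colour, which travels with it.

Two words are *equivalent* if a chain of moves and inverse moves joins them. A word is *null* if it is equivalent to a word containing a dead pair. The token permutations produced by chains from $w$ to itself form a group $\operatorname{Hol}(w)$ of permutations of the positions of $w$.

The next proposition says that every long non-null word has a large set of freely permutable tokens, while in some words such sets have bounded size on average.

**Proposition 3.1.** There are a rule and an integer $N\ge6$ with the following properties.

**(a)** For every $r$, every sufficiently long non-null word is equivalent to a word $w$ with a set $X$ of more than $r$ positions such that $\operatorname{Sym}(X)\le\operatorname{Hol}(w)$, and two adjacent positions in $X$ form a link.

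**(b)** For every $n=N^k$ with $k\ge1$, there is a nonempty set $\mathcal W$ of coloured words of length $n$ such that:

* $\mathcal W$ is closed under moves and inverse moves, and no member contains a dead pair;
* no word occurs in $\mathcal W$ with two different colourings;
* in each member, the multiplicities $\mu_c$ of the colours satisfy $\sum\mu_c^2\le2n$, and at least $n/2$ of them equal $1$.

### 3.1. The rule attached to a machine

A *machine* $T$ is a deterministic one-tape Turing machine with initial state $q_0$ and a tape alphabet containing $0$, $1$ and a blank. Let $\langle T\rangle$ be its binary description.

We run $T$ on cells $1,\dots,2N$. At cell $j$ it sees the tape symbol and a read-only label. The label gives the $j$-th bit of $\langle T\rangle$, if there is one, and says whether $j=1$ and whether $j=2N$. The state, symbol and label determine an instruction: *reject*, *halt* or *step*. A step writes a symbol, changes the state, moves the head left or right, and specifies a bit $e$.

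Put $B=2^{\lceil\log_2N\rceil^2}$. A letter of the alphabet $\Sigma_{T,N}$ consists of a tape symbol and one of the following marks:
$$\mathsf F_j\ (1\le j\le N),\qquad \mathsf L_j\ (1\le j<2N),\qquad \mathsf C_j,\ \mathsf R_j\ (2\le j\le2N),$$
$$\mathsf H_j(q,\tau)\quad(1\le j\le2N,\ q\text{ a state},\ 0\le\tau\le B).$$
We suppress tape symbols from the notation. The *address* of a letter is $j$ modulo $N$, taken in $\{1,\dots,N\}$.

The letter $\mathsf H_j(q,\tau)$ represents the head at cell $j$, in state $q$, at time $\tau$. It determines an instruction. We call it *rejecting* if $\tau=B$, or if its instruction is to reject, to step off the tape, or to halt with $j\ne2N$.

A *unit* is a word of one of three kinds, with arbitrary tape symbols:

* a *free letter* $\mathsf F_j$;
* a *claim* $\mathsf L_1\cdots\mathsf L_{j-1}\mathsf C_j$;
* an *active unit* $\mathsf L_1\cdots\mathsf L_{j-1}\mathsf H_j(q,\tau)\mathsf R_{j+1}\cdots\mathsf R_{2N}$.

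A word is *well formed* if it is a concatenation of units and its sequence of addresses is a repetition of $1,\dots,N$. A pair of letters is *legal* if it occurs in a well-formed word.

Define the rule $f_{T,N}$ as follows. Illegal pairs, and pairs containing a rejecting letter, are dead. On the other pairs we prescribe these moves. Unless stated otherwise, the tape symbols are unchanged and $e=0$.

1. **Claim.** $\mathsf F_1\mathsf F_2\to\mathsf L_1\mathsf C_2$, and $\mathsf C_j\mathsf F_i\to\mathsf L_j\mathsf C_{j+1}$ for $j<2N$ and $i\equiv j+1\pmod N$.
2. **Start.** $\mathsf L_{2N-1}\mathsf C_{2N}\to\mathsf L_{2N-1}\mathsf H_{2N}(q_0,0)$.
3. **Step.** $\mathsf H_j(q,\tau)\mathsf R_{j+1}\to\mathsf L_j\mathsf H_{j+1}(q',\tau+1)$ if the instruction is a right step, and $\mathsf L_{j-1}\mathsf H_j(q,\tau)\to\mathsf H_{j-1}(q',\tau+1)\mathsf R_j$ if it is a left step. The instruction supplies $q'$, the new symbol at cell $j$, and $e$.
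4. **Halt.** $\mathsf L_{2N-1}\mathsf H_{2N}(q,\tau)\to\mathsf L_{2N-1}\mathsf C_{2N}$ if the instruction is to halt.
5. **Link.** $\mathsf F_2\mathsf F_3\to\mathsf F_2\mathsf F_3$ with $e=1$, if the tape symbol of $\mathsf F_2$ is $1$.

These cases are disjoint. On all remaining pairs put $f_{T,N}(a,b)=(a,b,0)$. By inspection, each move and each inverse move preserves well-formedness.

Every unit can be *normalised*. For an active unit, apply step moves until a rejecting letter appears or a halt move applies. One of these happens because $\tau$ increases. In the first case the normalisation *fails*. In the second, the halt move produces a claim. A claim is turned into free letters by inverse claim moves, and a free letter is left alone.

For a concatenation of units $w$, possibly coloured, let $\nu(w)$ be the result of normalising each unit. It is undefined if some normalisation fails, and then $w$ is null. Directly from the definition:

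(∗) On well-formed coloured words, claim, step and halt moves do not change $\nu$.

### 3.2. The fixed point

Give each letter $a\in\Sigma_{T,N}$ a binary *name*, by writing its data in fields of fixed widths computed from $\langle T\rangle$ and $N$. Names have length $O(|\langle T\rangle|+\log^2N)$.

Call $a$ *flagged* if its mark is $\mathsf F_3$, or if its mark is $\mathsf F_2$ and its symbol is $1$. For large $N$, define a string $\operatorname{code}(a)$ of $N$ tape symbols. Its first symbol is $0$. Its second is $1$ if $a$ is flagged and $0$ otherwise. Then comes the name of $a$, followed by blanks.

**Lemma 3.2.** There are a machine $U$ and an integer $N\ge6$ with the following property. Put $\Sigma=\Sigma_{U,N}$ and $f=f_{U,N}$. Start $U$ in state $q_0$ at cell $2N$, on an arbitrary tape.

* Suppose the tape is $\operatorname{code}(a)\operatorname{code}(b)$, with $a,b\in\Sigma$ and $f(a,b)=(a',b',e)$. Then $U$ halts at cell $2N$, in fewer than $B$ steps, with tape $\operatorname{code}(a')\operatorname{code}(b')$. Its steps permute the tokens by the transposition $(2,\ N+2)$ if $e=1$, and trivially if $e=0$.
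* On every other tape, $U$ rejects.

*Proof.* Given $\langle T\rangle$, the integer $N$ in binary, and two strings, one can decide whether the strings name letters of $\Sigma_{T,N}$, and compute their flags and the value of $f_{T,N}$. A single algorithm does this in time polynomial in the length of its input. It only looks up instructions of $T$; it never runs $T$.

Let $U$ be the following machine, whose finite control depends on neither $T$ nor $N$.

1. Sweep the tape, and reject if a symbol other than $0$, $1$ or blank occurs. Extra tracks are now available as clean work space.
2. Count the cells to obtain $N$ in binary, and read a description $\langle T\rangle$ from the labels.
3. Check that the two halves of the tape are codes of letters $a,b\in\Sigma_{T,N}$, and compute $f_{T,N}(a,b)$. Reject if the check fails or the value is $0$.
4. If the value is $(a',b',e)$, write $\operatorname{code}(a')\operatorname{code}(b')$.
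5. If $e=1$, walk from cell $2$ to cell $N+2$, exchanging tokens at each step. Step left without exchanging. Then walk from cell $N+1$ to cell $2$, exchanging tokens at each step.
6. Erase the extra tracks and halt at cell $2N$.

No other step exchanges tokens. Item 5 produces the required transposition.

When $U$ is run as in §3.1, its labels spell $\langle U\rangle$, so $T=U$ above. For this fixed description, the calculations need space polynomial in $\log N$, and the whole run takes time polynomial in $N$. Since $B$ is superpolynomial in $N$, every sufficiently large $N$ works. ∎

Fix these $N,\Sigma,f$. A *free block* is a word with marks $\mathsf F_1\cdots\mathsf F_N$. Let $\sigma(a)$ be the free block with tape $\operatorname{code}(a)$, and extend $\sigma$ to words by concatenation. It is injective. Write $(i,j)$ for position $j$ of the $i$-th block.

On two adjacent free blocks we can apply claim moves and a start move, and then normalise. Lemma 3.2 gives two consequences.

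* Two adjacent free blocks form a null word unless they equal $\sigma(ab)$ for a pair $ab$ that is not dead.
* Every chain from $u$ to $u'$ lifts to a chain from $\sigma(u)$ to $\sigma(u')$. The lift permutes the tokens at the positions $(i,2)$ as the original chain permutes those at the positions $i$, and it fixes all other tokens.

In particular, if $u$ is null, then so is $\sigma(u)$.

### 3.3. Proof of Proposition 3.1(a)

Let $w$ be non-null, of length $n\ge8N$. All its pairs are legal. Hence its addresses are consecutive modulo $N$, and:

* $\mathsf L_j$ can only be followed by $\mathsf L_{j+1}$, $\mathsf C_{j+1}$ or $\mathsf H_{j+1}$;
* for $j<2N$, the marks $\mathsf H_j$ and $\mathsf R_j$ can only be followed by $\mathsf R_{j+1}$;
* every other mark ends a unit, and can only be followed by a mark that begins one.

After discarding fewer than $2N$ letters at each end, $w$ is therefore a concatenation of units. Normalise these. The result contains at least $n/N-6\ge2$ consecutive free blocks, and each has the form $\sigma(a)$ because $w$ is non-null. So $w$ is equivalent to a word containing $\sigma(u)$, where $u$ is non-null and $|u|\ge n/N-6$.

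Apply the same argument to $u$ and lift the resulting chain. By induction, for each $k$, every sufficiently long non-null word is equivalent to one containing $\sigma^{k+1}(b)$ for some letter $b$. The third letter $a$ of $\sigma(b)$ is flagged, so this word contains $\sigma^k(a)$ with $a$ flagged.

We claim that $\sigma^k(a)$ has a set $X_k$ of $2^k$ positions, all carrying flagged letters, with $\operatorname{Sym}(X_k)\le\operatorname{Hol}(\sigma^k(a))$. This is clear for $k=0$. Put $X_{k+1}=X_k\times\{2,3\}$. For $i\in X_k$, the letters at $(i,2)$ and $(i,3)$ are flagged and form a link, so their tokens can be exchanged. Lifted chains give $\operatorname{Sym}(X_k\times\{2\})$. Together these permutations generate $\operatorname{Sym}(X_{k+1})$, which proves the claim.

Now take $k\ge1$ with $2^k>r$. ∎

### 3.4. Proof of Proposition 3.1(b)

We construct nonempty sets $\mathcal W_k$ of coloured words of length $N^k$, and *reference colourings* $c_k$ of the $N^k$ positions, such that:

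1. $\mathcal W_k$ is closed under moves and inverse moves, and no member contains a dead pair;
2. no word occurs with two colourings;
3. if a member has a flagged letter at position $i$, the token there has colour $c_k(i)$;
4. every member has the same colour multiplicities as $c_k$.

Let $\mathcal W_0$ consist of a single coloured letter, with $c_0$ its colouring.

Given $\mathcal W_k$, put $c_{k+1}(i,2)=c_{k+1}(i,3)=c_k(i)$, and give each other position a new colour of its own. For $u\in\mathcal W_k$, colour $\sigma(u)$ as follows: position $(i,2)$ gets the colour of position $i$ in $u$, and every other position gets its reference colour. Define
$$\mathcal W_{k+1}=\{\text{well-formed coloured }w:\ \nu(w)=\sigma(u)\text{ for some }u\in\mathcal W_k\}.$$
This set contains every such $\sigma(u)$, and property 4 is immediate.

*Property 2.* The uncoloured word $w$ determines the uncoloured word $u$, hence the colouring of $u$ and that of $\sigma(u)$. It also determines the token permutation of its normalisation. So it determines its own colouring.

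*Property 3.* A flagged letter is free, so normalisation changes neither it nor its token. We may thus assume $w=\sigma(u)$. The positions $(i,3)$ have their reference colours. The letter at $(i,2)$ is flagged only if the $i$-th letter of $u$ is, and then its colour is $c_k(i)=c_{k+1}(i,2)$.

*Property 1.* Members are well formed and contain no rejecting letter, so they contain no dead pair. By (∗), only link and start moves need checking.

A link move acts on flagged letters at $(i,2)$ and $(i,3)$. Their colours agree by property 3, so the move leaves the coloured word unchanged.

Let $w\to w'$ be a start move on blocks $i$ and $i+1$. Then $\nu(w')$ is obtained from $\nu(w)$ by running $U$ on these two blocks.

* Suppose $\nu(w)=\sigma(u)$ with $u\in\mathcal W_k$. The pair $u_iu_{i+1}$ is not dead. By Lemma 3.2, $\nu(w')=\sigma(u')$ for a move $u\to u'$ of coloured words. Hence $w'\in\mathcal W_{k+1}$.
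* Suppose $\nu(w')=\sigma(u')$ with $u'\in\mathcal W_k$. The run did not reject. By Lemma 3.2, ignoring colours, $\nu(w)=\sigma(u)$ for a move $u\to u'$. Colour $u$ by the inverse move, so that $u\in\mathcal W_k$. The same run takes both coloured words $\nu(w)$ and $\sigma(u)$ to $\sigma(u')$. So they are equal, and $w\in\mathcal W_{k+1}$.

This completes the construction.

Let $S_k$ be the sum of the squares of the multiplicities of $c_k$. Then $S_0=1$ and $S_{k+1}=4S_k+(N-2)N^k$. Since $N\ge6$, induction gives $S_k\le2N^k$. Finally, $c_{k+1}$ has $(N-2)N^k\ge N^{k+1}/2$ colours of multiplicity one. ∎

## 4. A locally nilpotent quadratic ring

Put
$$s=t^2-t+1,\qquad M=\mathbb Z[t,t^{-1},s^{-1}],\qquad Q=\langle t,s\rangle\le M^\times,\qquad z=t-1.$$
Then $Q\cong\mathbb Z^2$, and $M$ is the cyclic $\mathbb ZQ$-module defined by the relation $s=t^2-t+1$. Since $s=1+z+z^2$, every element of $Q$ is congruent to $1$ modulo $zM$, and $M/z^DM=\mathbb Z[z]/(z^D)$ for every $D$.

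Fix the rule of Proposition 3.1. Let $V$ be the direct sum of copies of $M$ indexed by $\Sigma$, and write $a[m]$ for the element $m$ of the copy indexed by $a$. Tensor products are over $\mathbb Z$, with the diagonal action of $Q$.

Let $W\le V\otimes V$ be the subgroup generated by the following elements, for all $m,m'\in M$:
$$\begin{array}{ll}
a[m]\otimes b[m']&\text{if }f(a,b)=0,\\
a[m]\otimes b[m']-a'[m]\otimes b'[m']&\text{if }f(a,b)=(a',b',0),\\
a[m]\otimes b[m']+a'[m']\otimes b'[m]&\text{if }f(a,b)=(a',b',1),\\
a[m]\otimes b[m]&\text{if }ab\text{ is a link.}
\end{array}$$
It is $Q$-invariant. So $Q$ acts by automorphisms on the graded ring without identity
$$J=\bigoplus_{n\ge1}J_n=\Big(\bigoplus_{n\ge1}V^{\otimes n}\Big)\Big/(W).$$

For $w=a_1\cdots a_n$, write $w[m_1,\dots,m_n]=a_1[m_1]\cdots a_n[m_n]\in J_n$. Regard the $m_i$ as the tokens. A move changes this element at most by a sign, and the element is zero if $w$ is null.

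**Lemma 4.1.** If $V_0\le V$ is a finitely generated subgroup, then $V_0^n=0$ in $J$ for all large $n$.

*Proof.* We may assume that $V_0$ is generated by elements $a[m]$ with $m$ in a fixed set of size $r$. Consider a long product $w[m_1,\dots,m_n]$ of these generators, with $w$ non-null. Up to sign, we may assume that $w$ is as in Proposition 3.1(a).

Two positions in $X$ carry the same element of $M$. Use $\operatorname{Sym}(X)$ to bring these two tokens to the link. The product then vanishes by the last relation. ∎

For $D\ge1$, let $J^{(D)}$ be spanned by the elements $w[m_1,\dots,m_n]$ with $m_i\in z^{d_i}M$ and $n+\sum d_i\ge D$. Let $J^{(0)}=R=\mathbb Z\oplus J$ be the ring obtained by adjoining an identity. Then
$$V\cdot J^{(D)}\subseteq J^{(D+1)},\qquad(q-1)J^{(D)}\subseteq J^{(D+1)}\quad(q\in Q).\tag{2}$$
A *monomial of weight $D$* is an element $w[z^{d_1},\dots,z^{d_n}]$ with $n\ge2$ and $n+\sum d_i=D$.

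**Lemma 4.2.** For each $D\ge3N$ there is an additive map $\Psi$ from $R$ to a free abelian group such that $\Psi(J^{(D+1)})=0$, and at least $2^{D/(6N)-1}$ monomials of weight $D$ are sent, up to sign, to distinct members of a basis.

*Proof.* Choose $n=N^k$ with $k\ge1$ and $3n\le D<3Nn$. Take $\mathcal W$ from Proposition 3.1(b). Let
$$E=\bigoplus_c(M/z^DM)\,e_c,$$
with one summand for each colour. This is a free abelian group with basis $z^de_c$, $0\le d<D$, and we grade it by $d$.

Define $\Phi:J_n\to\bigwedge^n_{\mathbb Z}E$ by
$$\Phi(w[m_1,\dots,m_n])=m_1e_{c(1)}\wedge\dots\wedge m_ne_{c(n)}$$
if $w$ occurs in $\mathcal W$, where $c$ is its unique colouring there. For all other words the value is $0$.

This respects the first three kinds of relation, because $\mathcal W$ has no dead pairs and is closed under moves in both directions. It respects the last kind because uniqueness of the colouring forces the two tokens on a link to have the same colour.

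Let $\Psi$ be projection to $J_n$, followed by $\Phi$, followed by projection to degree $D-n$. It kills $J^{(D+1)}$.

Fix a member $w$ of $\mathcal W$, and choose exponents $d_i$ as follows.

* On the positions of each colour of multiplicity $\mu>1$, use $0,1,\dots,\mu-1$. These exponents sum to at most $\frac12\sum\mu_c^2\le n$.
* On all but one of the remaining positions, choose $0$ or $1$ freely. These exponents also sum to at most $n$.
* On the last position, choose the exponent that makes $\sum d_i=D-n$. It is nonnegative because $D\ge3n$.

There are at least $2^{n/2-1}\ge2^{D/(6N)-1}$ choices. Their images are wedge products of distinct $n$-element subsets of the basis of $E$. ∎

## 5. Proof of Theorem A

### 5.1. The group

Fix a finite tournament $I$: for distinct $i,j\in I$, exactly one of $i\to j$ and $j\to i$ holds. We require the following *extension property*: given at most four vertices, there is another vertex joined to them in any prescribed directions. A random tournament on $n$ vertices fails this with probability at most $16\binom n4(15/16)^{n-4}$, so such an $I$ exists.

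Let $\widetilde H$ be the group with generators $x_{ij}(v)$, for $i\to j$ and $v\in V$, and the following relations:

* **(R1)** $x_{ij}(u+v)=x_{ij}(u)x_{ij}(v)$;
* **(R2)** $[x_{ij}(u),x_{kl}(v)]=1$ if $j\ne k$ and $i\ne l$;
* **(R3)** $[x_{ij}(u),x_{jk}(v)]=[x_{ir}(u),x_{rk}(v)]$ if $i\to j\to k$ and $i\to r\to k$.

The group $Q$ acts on $\widetilde H$ through its action on $V$.

**Lemma 5.1.** There are $Q$-equivariant homomorphisms $x_{ij}:V^{\otimes n}\to\widetilde H$, for all $i\ne j$ and $n\ge2$, such that
$$[x_{ij}(\alpha),x_{kl}(\beta)]=1\qquad(j\ne k,\ i\ne l),\tag{S1}$$
$$[x_{ij}(\alpha),x_{jk}(\beta)]=x_{ik}(\alpha\beta)\qquad(i\ne k).\tag{S2}$$
Here $\alpha,\beta$ are homogeneous tensors of positive degree for which the left side is defined.

*Proof.* We first work with strings of elements of $V$, and construct $x_{ik}(\omega)$ satisfying (S2) by induction on the length $n$ of $\omega$. For $n=2$, use (R3) and the extension property. Let $n\ge3$, and assume this has been done for shorter strings.

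First, (S1) holds whenever $\alpha$ and $\beta$ each have length less than $n$. We induct on the sum of their lengths, starting from (R2). By symmetry, suppose that $\beta=\beta_1\beta_2$ with both parts nonempty. Choose $r\notin\{i,j,k,l\}$ with $k\to r\to l$. Then $x_{kl}(\beta)=[x_{kr}(\beta_1),x_{rl}(\beta_2)]$, and $x_{ij}(\alpha)$ commutes with both entries.

Now fix $i\ne k$ and $\omega=v_1\cdots v_n$. A *cut* is a pair $(m,j)$ with $1\le m<n$ and $j\notin\{i,k\}$, such that $i\to j$ if $m=1$ and $j\to k$ if $m=n-1$. Its *value* is
$$[x_{ij}(v_1\cdots v_m),\,x_{jk}(v_{m+1}\cdots v_n)].$$

We show that cuts $(m,j)$ and $(m+1,r)$ with $j\to r$ have equal values. Put
$$a=x_{ij}(v_1\cdots v_m),\qquad b=x_{jr}(v_{m+1}),\qquad c=x_{rk}(v_{m+2}\cdots v_n).$$
By induction, $d=[a,b]$ equals $x_{ir}(v_1\cdots v_{m+1})$, and $e=[b,c]$ equals $x_{jk}(v_{m+1}\cdots v_n)$. By (S1), $a$ commutes with $c$, and $e$ commutes with $c$ and $d$. Hence
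$$aea^{-1}=[db,c]=ded^{-1}[d,c]=[d,c]\,e.$$
So $[a,e]=[d,c]$, which is the required equality.

Call two such cuts neighbours. By the extension property, any two cuts at level $m$ have a common neighbour at level $m+1$ if $m<n-1$, and at level $m-1$ if $m>1$. Thus all cuts have the same value. We define $x_{ik}(\omega)$ to be this value, completing the induction.

By (S1), the elements $x_{ik}(\cdot)$ commute with each other, and with all $x_{ij}(\cdot)$ and $x_{jk}(\cdot)$. So the commutator in (S2) is multiplicative in each argument. By induction, $x_{ik}(v_1\cdots v_n)$ is additive in each entry. The maps and both identities therefore extend to tensors. Equivariance follows from the construction. ∎

Let $H$ be the quotient of $\widetilde H$ by the relations

* **(R4)** $x_{ij}(\omega)=1$ for $i\ne j$ and $\omega\in W$.

By (S2), the maps $x_{ij}$ descend to homomorphisms $J_n\to H$. We define
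$$\Gamma=H\rtimes Q.$$

### 5.2. Amenability

Let $V_0\le V$ be finitely generated, and let $G\le H$ be generated by all the $x_{ij}(V_0)$. By (S2), it contains all the $x_{ij}(V_0^n)$. Let $G_m$ be the normal closure in $G$ of the $x_{ij}(V_0^n)$ with $n\ge m$. By Lemma 4.1, $G_m=1$ for large $m$.

Since $I$ has no pair of opposite edges, (S1) or (S2) applies to any two generators of $G$, taken in a suitable order. Hence $G'\le G_2$.

Fix $i\ne j$. Let $P$ be the subgroup generated by all the $x_{kl}(V_0^n)$ with $n\ge1$ and $\{k,l\}\ne\{i,j\}$. By (S1) and (S2), $P$ is normal in $G$. By (S2), it also contains $x_{ij}(V_0^n)$ and $x_{ji}(V_0^n)$ for $n\ge2$. Thus $P\ge G_2$.

If $n\ge m$, then (S1) and (S2) show that $x_{ij}(V_0^n)$ commutes with the generators of $P$ modulo $G_{m+1}$. So it centralises $G_2$ modulo $G_{m+1}$. This holds for all $i\ne j$, and the centraliser of a normal subgroup is normal. Therefore
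$$[G_m,G_2]\le G_{m+1}\qquad(m\ge2).$$

It follows that $G_2$, and hence $G'$, is nilpotent. The group $H'$ is the directed union of these groups $G'$, so it is locally nilpotent. Since $\Gamma''\le H'$, part 1 of Theorem A follows.

### 5.3. Finite presentation

The next lemma is a form of Baumslag's argument [5].

**Lemma 5.2.** Let $Q$ act on a group $A$ generated by the $Q$-orbits of elements $y_a$, $a\in\Sigma$. Write $y_{a,i}=t^i\cdot y_a$, and suppose that
$$s\cdot y_a=y_{a,2}\,y_{a,1}^{-1}\,y_{a,0}.\tag{3}$$
Let $\perp$ be a binary relation on $A$, invariant under the diagonal action of $Q$, such that all the sets $\{u:u\perp v\}$ and $\{v:u\perp v\}$ are subgroups. If $y_{a,i}\perp y_{b,j}$ for all $a,b$ and $0\le i,j\le2$, then $u\perp v$ for all $u,v\in A$.

*Proof.* Let $n\ge3$, and suppose that $y_{a,i}\perp y_{b,j}$ whenever $|i-j|<n$. Applying $s$ to $y_{a,0}\perp y_{b,n-2}$ gives
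$$u:=y_{a,2}\,y_{a,1}^{-1}\,y_{a,0}\ \perp\ y_{b,n}\,y_{b,n-1}^{-1}\,y_{b,n-2}.$$
We already know that $u\perp y_{b,n-1}$ and $u\perp y_{b,n-2}$, so $u\perp y_{b,n}$. We also know that $y_{a,2}\perp y_{b,n}$ and $y_{a,1}\perp y_{b,n}$, so $y_{a,0}\perp y_{b,n}$. The symmetric argument gives $y_{a,n}\perp y_{b,0}$.

By induction and $t$-invariance, $\perp$ holds throughout the subgroup $A_0$ generated by all the $y_{a,i}$. By (3), $A$ is the ascending union of the subgroups $s^{-n}\cdot A_0$. So $\perp$ holds throughout $A$. ∎

The module $V$, with $y_a=a[1]$, satisfies (3). Call the finitely many pairs $(a[t^i],b[t^j])$ with $0\le i,j\le2$ *basic*. We apply the lemma four times.

*Relations (R1).* Consider the group generated by $t$, $s$ and the $y_a$, with the relations $[t,s]=1$, (3), and $[y_{a,i},y_{b,j}]=1$ for $0\le i,j\le2$. Here $t$ and $s$ act by conjugation. Apply Lemma 5.2 to the normal closure of the $y_a$, with $\perp$ meaning "commutes with". This normal closure is abelian, so by (3) it is a quotient of the module $V$. Thus we have a finite presentation of $V\rtimes Q$.

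Take one copy of $V\rtimes Q$ for each edge of $I$, and amalgamate them over $Q$. The result is finitely presented. The group $\Gamma$ is its quotient by (R2), (R3) and (R4).

*Relations (R2).* For fixed indices, let $u\perp v$ mean that (R2) holds for $(u,v)$. By Lemma 5.2, it suffices to impose (R2) for basic pairs.

*Relations (R3).* Assume (R1) and (R2). Let $u\perp v$ mean that (R3) holds for $(u,v)$ and all indices.

If $u\perp v$, then $[x_{ij}(u),x_{jk}(v)]$ commutes with $x_{ij}(V)$ and $x_{jk}(V)$. To see this, rewrite it with a middle index $r\ne j$ and apply (R2). Consequently, if $u\perp v$ and $u'\perp v$, then
$$[x_{ij}(u\pm u'),x_{jk}(v)]=[x_{ij}(u),x_{jk}(v)]\,[x_{ij}(u'),x_{jk}(v)]^{\pm1},$$
which is independent of $j$. So $\{u:u\perp v\}$ is a subgroup. The same holds in the second variable. By Lemma 5.2, it suffices to impose (R3) for basic pairs.

*Relations (R4).* Let $u\perp v$ mean that $u\otimes v$ lies in the $\mathbb ZQ$-submodule generated by the tensors of basic pairs. Lemma 5.2 shows that $V\otimes V$ is a finitely generated $\mathbb ZQ$-module. Since $\mathbb ZQ$ is Noetherian, $W$ is finitely generated too. The maps $x_{ij}$ are equivariant homomorphisms, so it suffices to impose (R4) for finitely many $\omega$.

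Hence $\Gamma$ is finitely presented.

### 5.4. Growth

Let $x_{ij}(v)$ act on the column vectors $R^I$ by the elementary matrix $1+vE_{ij}$, and let $Q$ act on each entry. The defining relations hold, so this is an action of $\Gamma$. By (S2), each $x_{ij}(\alpha)$ acts by $1+\alpha E_{ij}$.

By (2), $\Gamma$ preserves the filtration $(J^{(D)})^I$ and acts trivially on its successive quotients. Thus the augmentation ideal $\varpi_{\mathbb Z}$ of $\mathbb Z\Gamma$ satisfies
$$\varpi_{\mathbb Z}^D\,R^I\subseteq(J^{(D)})^I.$$

Fix $D\ge3N$ and $i\ne j$. Let $\Psi$ be as in Lemma 4.2, and let $\mathbf e_j\in R^I$ be the $j$-th standard vector. Define an additive map on $\mathbb Z\Gamma$ by
$$\psi(\xi)=\Psi\big((\xi\,\mathbf e_j)_i\big).$$
It vanishes on $\varpi_{\mathbb Z}^{D+1}$, and $\psi(x_{ij}(\alpha)-1)=\Psi(\alpha)$.

We have $[t,x_{kl}(v)]=x_{kl}(zv)$, so $x_{kl}(a[z^d])\in\gamma_{d+1}\Gamma$. By (S2), it follows that $x_{ij}(\alpha)\in\gamma_D\Gamma$ for every monomial $\alpha$ of weight $D$.

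Recall that $g-1\in\varpi_{\mathbb Z}^n$ whenever $g\in\gamma_n\Gamma$. So $g\mapsto\psi(g-1)$ is a homomorphism on $\gamma_D\Gamma$ that kills $\gamma_{D+1}\Gamma$. By Lemma 4.2 its image has rank at least $2^{D/(6N)-1}$. Hence
$$r_D(\Gamma)\ge2^{D/(6N)-1}.$$

Finally, let $K$ be any field. The map $K\otimes\psi$ kills the $(D+1)$-st power of the augmentation ideal of $K\Gamma$. The elements $x_{ij}(\alpha)-1$ lie in its $D$-th power. For the monomials $\alpha$ of Lemma 4.2, their images are distinct basis vectors up to sign, so they are linearly independent over $K$. Hence
$$a_D(\Gamma;K)\ge2^{D/(6N)-1}.$$

Part 2 of Theorem A follows for any $1<\lambda<2^{1/(6N)}$. ∎

## References

1. L. Bartholdi, *On amenability of group algebras, I*, Israel J. Math. 168 (2008), 153–165.
2. L. Bartholdi, *On amenability of group algebras, II: graded algebras*, arXiv:math/0611709.
3. L. Bartholdi, *Amenability of Lie, group and Hopf algebras*, arXiv:2609.10373.
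4. L. Bartholdi and R. Grigorchuk, *Lie methods in growth of groups and groups of finite width*, arXiv:math/0002010.
5. G. Baumslag, *A finitely presented metabelian group with a free abelian derived group of infinite rank*, Proc. Amer. Math. Soc. 35 (1972), 61–62.
6. J. Bell and B. Greenfeld, *Amenability of monomial algebras, minimal subshifts, and free subalgebras*, Int. Math. Res. Not. 2023, no. 24, 21467–21493.
7. B. Durand, A. Romashchenko and A. Shen, *Fixed-point tile sets and their applications*, J. Comput. System Sci. 78 (2012), 731–764.
8. M. Ershov, *Kazhdan quotients of Golod–Shafarevich groups* (with appendices by M. Ershov and A. Jaikin-Zapirain), arXiv:0908.3734.
9. M. Ershov, *Golod–Shafarevich groups: a survey*, Internat. J. Algebra Comput. 22 (2012), 1230001.
10. R. Grigorchuk, *Degrees of growth of $p$-groups and torsion-free groups*, Mat. Sb. 126 (1985), 194–214.
11. R. Grigorchuk, *On the Hilbert–Poincaré series of graded algebras associated with groups*, Math. USSR-Sb. 66 (1990), 211–229.
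12. I. Ivanov-Pogodaev and A. Kanel-Belov, *Construction of infinite finitely presented nilsemigroup*, preprint, 2014.
13. S. Krstić and J. McCool, *Presenting $GL_n(k\langle T\rangle)$*, J. Pure Appl. Algebra 141 (1999), 175–183.
14. A. Lichtman, *Growth in enveloping algebras*, Israel J. Math. 47 (1984), 296–304.
15. V. Petrogradsky, *Growth of finitely generated polynilpotent Lie algebras and groups, generalized partitions, and functions analytic in the unit circle*, Internat. J. Algebra Comput. 9 (1999), 179–212.
16. A. Vershik, *Amenability and approximation of infinite groups*, Selecta Math. Soviet. 2 (1982), 311–330.
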